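\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{claim}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{setup}[prop]{Set-Up}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
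\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\mingon}{min.gon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{On Irrationality of Fano Schemes of Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of growth of the measures of irrationality of the Fano scheme $F$ of $r$-planes on a very general hypersurface of degree $d$ in $\PP^n$. For fixed $r$ and $n=o(d^{r+1})$, the least gonality of a curve on $F$, the covering gonality and the degree of irrationality are all equal to $d^{(1-o(1))\binom{d+r}{r}}$ whenever $\dim F>0$. The earlier lower bounds were polynomial in $d$. For lines on Fano hypersurfaces with $n=o(d^2/\log^3d)$, we show that the three invariants equal $d!$ up to a subexponential factor.
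\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an irreducible complex projective variety of positive dimension. Two standard ways to measure how far $F$ is from being rational or uniruled are the \textit{degree of irrationality} and the \textit{covering gonality} \cite{BDELU}:
\begin{align*}
\irr(F)&:=\min\{\deg\varphi \mid \varphi:F\dashrightarrow \PP^{\dim F}\text{ is dominant}\},\\
\covgon(F)&:=\min\{m \mid \text{a general point of $F$ lies on a curve of gonality $m$}\}.
\end{align*}
Here curves are irreducible, and the gonality of a curve is that of its normalization. We also write $\mingon(F)$ for the least gonality of any curve on $F$, so that
\[ \mingon(F)\leq \covgon(F)\leq \irr(F).\]

Lower bounds for these invariants usually come from the Cayley--Bacharach property of the fibers of a map to projective space. For a complete intersection the resulting bound is additive in the degrees of the equations, whereas projection gives a multiplicative upper bound. The problem of closing this gap was raised in \cite{BDELU} and solved by Chen, Church and Zhao \cite{CCZ}.

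We consider the same problem for Fano schemes. Let $X\subset\PP^n$ be a general hypersurface of degree $d\geq3$, let $r\geq 1$, and let $F=F_r(X)$ be the scheme of $r$-planes in $X$. Put
\[ c=\binom{d+r}{r},\qquad \delta=(r+1)(n-r)-c.\]
We always assume that $\delta\geq1$. Then $F$ is smooth and irreducible of dimension $\delta$, and $K_F=\cO_F\big(\binom{d+r}{r+1}-n-1\big)$ in the Pl\"ucker embedding \cite{DM}. When $K_F$ is ample, \cite{BDELU} and B\'ezout's theorem give
\[ \binom{d+r}{r+1}-n+1\ \leq\ \covgon(F)\ \leq\ \irr(F)\ \leq\ d^{\,c}.\]
For lines the two ends are roughly $d^2/2-n$ and $d^{d+1}$. Gounelas and Kouvidakis \cite{GK} computed $\covgon(F)$ and $\irr(F)$ for the lines on a very general cubic threefold. Riedl and Yang \cite{RY1} proved that $F_1(X)$ contains no rational curves if $X$ is very general and $n\leq (d+1)(d+2)/6$. Bastianelli, Ciliberto, Flamini and Supino \cite{BCFS} gave conditions excluding rational and elliptic curves for every $r$. To our knowledge, no lower bound growing faster than a polynomial in $d$ was available.

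Our first result says that on a logarithmic scale the upper bound is the correct one, even for curves that do not move.

\begin{mainthm}\label{thm:A}
For each $r\geq 1$ there is a constant $\kappa$ with the following property. If $X\subset\PP^n$ is a very general hypersurface of degree $d\geq3$ and $F=F_r(X)$ has positive dimension, then
\[ d^{\,c}\exp\Big(-\kappa\sqrt{nd^{r-1}}\,\log d-\kappa\, d^r\log\log d\Big)\leq\mingon(F)\leq\irr(F)\leq d^{\,c}.\]
In particular, if $d\to\infty$ and $n=o(d^{r+1})$, then each of $\mingon(F)$, $\covgon(F)$ and $\irr(F)$ equals
\[ d^{(1-o(1))\binom{d+r}{r}}.\]
\end{mainthm}

The exponent $r+1$ in the condition on $n$ cannot be raised. Indeed $F$ is a Fano variety, hence uniruled, as soon as $n\geq\binom{d+r}{r+1}$.

When $n$ is somewhat larger than its least possible value, we can be more precise. Put
\[ \nu_t=\binom{t+r-1}{r-1},\qquad \nu=\nu_d,\qquad P=\prod_{a=1}^d a^{\nu_{d-a}}.\]
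The number $P$ is the product of the degrees of the equations for the $r$-planes of $X$ that contain a given $(r-1)$-plane of $X$.

\begin{mainthm}\label{thm:B}
In the situation of Theorem \ref{thm:A}, suppose that $n-r\geq\binom{d+r-1}{r}$. Then, with $\kappa$ depending only on $r$,
\[ P\exp\Big(-\kappa\sqrt{nd^{r-1}}\,(\log d)^{3/2}\Big)\leq\mingon(F)\leq\irr(F)\leq d^{\nu}P.\]
\end{mainthm}

For $r=1$ we have $\nu=1$ and $P=d!$, which gives the following.

\begin{maincor}\label{cor:C}
Let $F$ be the variety of lines on a very general hypersurface of degree $d$ in $\PP^n$, where $3\leq d<n$. Then, for an absolute constant $\kappa$,
\[ d!\,\exp\big(-\kappa\sqrt n\,(\log d)^{3/2}\big)\leq\mingon(F)\leq\covgon(F)\leq\irr(F)\leq d\cdot d!.\]
Hence all three invariants equal $d!\exp(o(d))$ if $n=o(d^2/\log^3d)$.
\end{maincor}

Such a hypersurface is covered by lines, and yet in the latter range every one-parameter family of lines on it has a base of gonality at least about $d!$. The connecting gonality and the invariants $\mathrm{uni.irr}$ and $\mathrm{stab.irr}$ of \cite{Bas} lie between $\covgon$ and $\irr$, so they satisfy all the estimates above. We do not obtain exact values, and we do not determine the rate of growth when $n$ is comparable to $d^{r+1}$.

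The proof follows the plan of \cite{CCZ}. One bounds the degrees of curves on a larger variety $Y\supset F$, deduces that an adjoint series on $Y$ separates many points, and restricts it to $F$. The Grassmannian technique of \cite{RY2} then passes from covering curves to all curves. Two difficulties arise for Fano schemes. First, $F$ is cut out by a section of a bundle that does not split. We take for $Y$ the variety of planes meeting a suitable collection of linear sections of $X$, and we use Newton interpolation to degenerate an affine chart of $Y$ to a complete intersection with independent equations. Second, $\dim Y$ exceeds the degrees of these equations, and the estimates of \cite{CCZ} do not apply in that case. We prove a degree bound that remains useful in high dimension, and we separate points by the method of Helmke \cite{Hel}.

In \S2 we bound the degrees of curves, in \S3 we treat separation of points, and \S4 contains the proofs of the theorems.

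\section{Degrees of curves}

Put $s=n-r$, and let $\GG$ be the Grassmannian of $r$-planes in $\PP^n$. Its dimension is $M=(r+1)s$. Since $M>c>rd$, we have
\begin{equation}\label{eq:ds}
d\leq 2s.
\end{equation}
Choose coordinates $(x,y)=(x_0,\dots,x_r,y_1,\dots,y_s)$ on $\PP^n$. By sending a linear map to its graph we identify
\[ \Aff=\Hom(\CC^{r+1},\CC^s)\]
with an open subset of $\GG$, whose origin is the plane $\Lambda_0=\{y=0\}$. The \textit{degree} of a curve in $\Aff$ will mean the Pl\"ucker degree of its closure. Translations of $\Aff$ are induced by automorphisms of $\PP^n$, so they preserve degrees.

Given a finite system $p$ of polynomials on $\Aff$ vanishing at $0$, let $e(p)$ be the least degree of a curve through $0$ in the zero set of $p$. If there is no such curve we put $e(p)=\infty$. Since Chow varieties are projective, in any algebraic family of such systems
\begin{equation}\label{eq:closed}
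\text{the locus where $e(p)\leq l$ is closed, for every integer $l$.}
\end{equation}

Fix vectors $u_1,\dots,u_R\in\CC^{r+1}$, with $R\geq r+1$, any $r+1$ of which are linearly independent.

\begin{definition}
Let $a=(a_i)$ and $b=(b_i)$ be $R$-tuples of integers with $a_i\geq1$ and $b_i\geq0$. A \textit{system of type} $(a,b)$ consists, for each $i$, of one polynomial of degree at most $a_i$ without constant term and of $b_i$ linear forms on $\CC^s$, all pulled back to $\Aff$ by $\Phi\mapsto\Phi u_i$. We denote by $e(a,b)$ the supremum of $e(p)$ over all systems of this type.
\end{definition}

By \eqref{eq:closed}, a very general system of type $(a,b)$ attains the supremum. The next lemma is a local form of the breaking argument in \cite[\S\S2--3]{CCZ}.

\begin{lem}\label{lem:break}
Suppose that $a_i\geq2$. Let $a'$ and $a''$ be obtained from $a$ by replacing $a_i$ with $a_i-1$ and with $1$ respectively, and let $b'$ be obtained from $b$ by replacing $b_i$ with $b_i+1$. Then
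\[ e(a,b)\geq\min\{\,e(a',b)+e(a'',b),\ e(a',b')\,\}.\]
\end{lem}

\begin{proof}
We may assume that $l=e(a,b)$ is finite. Take a very general system $(p,g,\ell)$ of type $(a',b')$, where $g$ is the polynomial of degree $a_i-1$ in $\Phi u_i$, $\ell$ is one of the linear forms in $\Phi u_i$, and $p$ denotes the remaining equations. Then $(p,g)$ and $(p,\ell)$ are very general of types $(a',b)$ and $(a'',b)$. Put $h=g\ell$, so that $(p,h)$ has type $(a,b)$, and let $W$ be the zero set of $p$.

Suppose first that $h$ vanishes on every component of $W$ through $0$. As $g$ and $\ell$ are general, $\Phi u_i$ vanishes on these components, and hence so do both $g$ and $\ell$. Therefore $e(a',b')=e(p,g,\ell)=e(p,h)\leq l$.

Otherwise $W$ contains a curve through $0$ on which $h$ is not identically zero. For each $\Phi\in W$, the translated system
\[ \big(p(\Phi+\,\cdot\,),\ h(\Phi+\,\cdot\,)-h(\Phi)\big)\]
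has type $(a,b)$. So $\Phi$ lies on a curve in $W$ of degree at most $l$ along which $h$ is constant. After a finite base change, we obtain the following data:
\begin{enumerate}
\item a smooth pointed curve $(T,0)$ and a morphism $t\mapsto\Phi_t\in W$, with $\Phi_0=0$ and $h(\Phi_t)\neq0$ for $t\neq0$;
\item an integral closed surface $\Gamma\subset\GG\times T$, flat over $T$ with fibers of degree at most $l$, which contains the points $(\Phi_t,t)$ and satisfies $p=0$ and $h=h(\Phi_t)$ on $\Gamma^\circ=\Gamma\cap(\Aff\times T)$.
\end{enumerate}
The function $g$ on $\Gamma^\circ$ vanishes at $(0,0)$ and has no zeros over $T\setminus\{0\}$. By the principal ideal theorem it vanishes on a component $C'$ of the fiber $\Gamma_0$ that passes through $0$. In the same way $\ell$ vanishes on a component $C''$ of $\Gamma_0$ through $0$. If $C'=C''$, then $l\geq e(a',b')$. If not, then $l\geq\deg C'+\deg C''\geq e(a',b)+e(a'',b)$.
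\end{proof}

\begin{prop}\label{prop:degree}
Let $k\geq1$ be an integer, and suppose that $k<a_i\leq d$ for all $i$. Then
\[ e(a,0)\geq d^{-2M/k}\prod_{i=1}^R(a_i-k).\]
\end{prop}

\begin{proof}
Put $\lambda=d^{1/k}$, and define
\[ \psi(1)=1,\qquad \psi(j+1)=\min\{\psi(j)+1,\ \lambda\psi(j)\}.\]
Writing $|b|=\sum b_i$, we show that every type $(a,b)$ with $a_i+b_i\leq d$ for all $i$ satisfies
\begin{equation}\label{eq:potential}
e(a,b)\geq\lambda^{|b|-2M}\prod_i\psi(a_i).
\end{equation}
We use induction on $\sum a_i$. If some $a_i\geq2$, then \eqref{eq:potential} follows from Lemma \ref{lem:break}, because $\psi(a_i)$ is at most $\psi(a_i-1)+\psi(1)$ and at most $\lambda\psi(a_i-1)$.

So let all $a_i=1$. If $|b|\leq2M$, the right side of \eqref{eq:potential} is at most $1$ and there is nothing to prove. If $|b|>2M$, then $\sum\min\{b_i,s\}\geq M$ by \eqref{eq:ds}. Choose integers $0\leq\mu_i\leq\min\{b_i,s\}$ with sum $M$. Write the list $y_1,\dots,y_s$ down $r+1$ times in a row, cut the result into consecutive blocks of lengths $\mu_1,\dots,\mu_R$, and use the $i$-th block as linear forms in $\Phi u_i$. Each $y_j$ occurs in $r+1$ different blocks, so these equations force $y_j\circ\Phi=0$ for all $j$. Hence $e(a,b)=\infty$, and \eqref{eq:potential} is proved.

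Finally put $w=1/(\lambda-1)$. The sequence $\psi$ is multiplied by $\lambda$ at each step while it is less than $w$, and afterwards it increases by $1$ at each step. Since $w\leq k/\log d\leq d=\lambda^k$, we have $\psi(k+1)\geq w$. Also $\psi(k+1)\geq1$, so $\psi(j)\geq j-k$ for all $j>k$. Now take $b=0$ in \eqref{eq:potential}.
\end{proof}

We apply this in the following situation.

\begin{setup}\label{setup}
Fix an integer $k$ with $1\leq k\leq d/2$. Put $R=\binom{d-k-1+r}{r}$, and let $u_1,\dots,u_R$ be general points of the affine hyperplane $\{x_0=1\}\subset\CC^{r+1}$. For a form $f(x,y)$ of degree $d$, let $F_f\subset\GG$ be its Fano scheme and put
\[ Y_f=\{\Phi\in\Aff\mid f(u_i,\Phi u_i)=0\text{ for }i=1,\dots,R\}.\]
Thus $F_f\cap\Aff\subset Y_f$. We also put
\[ D=P\cdot d^{-k\nu-2M/k}.\]
\end{setup}

\begin{cor}\label{cor:degree}
In Set-Up \ref{setup}, let $f$ be general. Then there is a dense open subset $U\subset F_f\cap\Aff$ such that every curve in $Y_f$ meeting $U$ has degree at least $D$.
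\end{cor}

\begin{proof}
The pairs $(\Phi,f)$ with $\Phi\in F_f\cap\Aff$ form a vector bundle over $\Aff$. By \eqref{eq:closed}, those for which $\Phi$ lies on a curve in $Y_f$ of degree less than $D$ form a closed subset. It is enough to find one pair outside this subset.

There are exactly $R$ monomials in $x_1,\dots,x_r$ of degree at most $d-k-1$. List them so that their degrees $t_1\leq\dots\leq t_R$ are nondecreasing. As the $u_i$ are general, all leading principal minors of the matrix of their values at the $u_i$ are nonzero. After homogenizing we therefore get forms $q_j(x)$ of degree $t_j$ with
\[ q_j(u_j)=1,\qquad q_j(u_i)=0\quad\text{for }i<j.\]
Put $a_j=d-t_j$. Each integer $a$ with $k<a\leq d$ occurs $\nu_{d-a}\leq\nu$ times among the $a_j$, so
\[ \frac{P}{\prod_j(a_j-k)}=\prod_{a=1}^k a^{\nu_{d-a}}\prod_{a=k+1}^d\Big(\frac a{a-k}\Big)^{\nu_{d-a}}\leq\Big(\frac{d!}{(d-k)!}\Big)^{\nu}\leq d^{k\nu}.\]
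By Proposition \ref{prop:degree}, there are polynomials $g_j(y)$ of degree at most $a_j$, without constant term, such that the system $p=(g_j(\Phi u_j))_j$ has $e(p)\geq D$.

For $\varepsilon\neq0$ consider the form of degree $d$
\[ f_\varepsilon=\sum_{j=1}^R\varepsilon^{-j}\,q_j(x)\,x_0^{a_j}g_j(y/x_0).\]
It vanishes on $\Lambda_0$, and
\[ \varepsilon^if_\varepsilon(u_i,\Phi u_i)=g_i(\Phi u_i)+\sum_{j<i}\varepsilon^{i-j}q_j(u_i)\,g_j(\Phi u_i).\]
These equations for $Y_{f_\varepsilon}$ specialize to $p$ at $\varepsilon=0$. By \eqref{eq:closed}, the pair $(0,f_\varepsilon)$ has the required property for general $\varepsilon$.
\end{proof}

\section{Separation of points}

In this section we cut down log canonical centers by the method of Helmke \cite{Hel}, in the form for several points used by Ghidelli and Lacini \cite[\S3]{GL}. Our line bundle is not ample, and we need an extra estimate coming from linear projection, so we give the argument in full.

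Let $Y$ be a smooth variety of dimension $N$, and let $\Delta$ be an effective $\QQ$-divisor such that $(Y,\Delta)$ is log canonical (lc) at a point $x$. We count $Y$ itself as an lc center. We use three known facts.
\begin{enumerate}
\item There is an lc center $V$ through $x$ that is contained in all the others, the \textit{minimal center} at $x$ \cite[Proposition 1.5]{Kaw}.
\item It satisfies $\mult_xV\leq\binom N{\dim V}$ \cite[Theorem 4.3]{Hel}.
\item If $(Y,\Delta)$ is klt at $x$, then for nonzero ideals $\fa,\fb\subset\fm_x$
\[ \lct_x(\Delta;\fa+\fb)\leq\lct_x(\Delta;\fa)+\lct_x(\Delta;\fb).\]
This follows from the summation formula $\cJ(\Delta;(\fa+\fb)^t)=\sum_{t'+t''=t}\cJ(\Delta;\fa^{t'}\fb^{t''})$ of \cite[Theorem 3.2]{Tak}, \cite[Corollary 2]{JM}.
\end{enumerate}
We write $\beta_x(\Delta)=\lct_x(\Delta;\fm_x)$.

\begin{lem}\label{lem:lct}
Let $V$ be the minimal center of $(Y,\Delta)$ at $x$. If $\fa,\fb\subset\fm_x$ are nonzero ideals of $\cO_{Y,x}$ with $\fa\subset I_V+\fb$, then $\lct_x(\Delta;\fa)\leq\lct_x(\Delta;\fb)$. Moreover $\beta_x(\Delta)\leq\dim V$.
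\end{lem}

\begin{proof}
Both statements are clear if $V=Y$. Otherwise apply (3) to the ideals $I_V$ and $\fb$ and the divisor $(1-\varepsilon)\Delta$. On a common log resolution all the thresholds are minima of finitely many continuous functions of $\varepsilon$. Since $\lct_x(\Delta;I_V)=0$, the first statement follows on letting $\varepsilon\to0$.

Put $j=\dim V$. If $j=0$, then $\beta_x(\Delta)=0$. If $j>0$, choose an ideal $\fb\subset\fm_x$ with $j$ generators whose image in $\cO_{V,x}$ is a reduction of the maximal ideal. Then there is an $l_0$ such that $\fm_x^{l+l_0}\subset I_V+\fb^l$ for all $l\geq1$. An ideal with $j$ generators has threshold at most $j$, so $\beta_x(\Delta)/(l+l_0)\leq j/l$. Now let $l\to\infty$.
\end{proof}

\begin{prop}\label{prop:separate}
Let $Y$ be a smooth projective variety of dimension $N$, let $\varphi$ be a morphism from $Y$ to a projective space, and put $L=\varphi^*\cO(1)$. Let $Z\subset Y$ be a set of $m\geq1$ points such that $\varphi$ is a closed embedding over a neighborhood of $\varphi(Z)$. Suppose that $L^j\cdot V\geq D>0$ for every irreducible subvariety $V$ of dimension $j\geq1$ that meets $Z$. Put
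\[ \tau_j=\min\Big\{m^{1/j},\ \frac{3N}{j}\Big(\frac mD\Big)^{1/j}\Big\}.\]
If $\alpha$ is an integer with
\begin{equation}\label{eq:budget}
\alpha>\sum_{i=1}^N\ \max_{i\leq j\leq N}\tau_j,
\end{equation}
then some section of $K_Y+\alpha L$ is nonzero at exactly one point of $Z$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$. We construct a sequence of triples $(\Delta_i,Z_i,V_i)$, starting from $(0,Z,Y)$, with the following properties. The effective $\QQ$-divisor $\Delta_i$ is $\QQ$-linearly equivalent to a multiple of $L$. The set $Z_i$ of points of $Z$ at which $(Y,\Delta_i)$ is lc is nonempty. The minimal center at every point of $Z_i$ is $V_i$. We put $\rho_i=\max_{x\in Z_i}\beta_x(\Delta_i)$, so that $\rho_i\leq\dim V_i$ by Lemma \ref{lem:lct}.

Suppose that $j=\dim V_i\geq1$. For $q\gg0$ and $l=\lceil q/(\tau_j+\eta)\rceil$, there is a form $h$ of degree $q$ that does not vanish identically on $V_i$ and whose local equation satisfies
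\begin{equation}\label{eq:h}
h\in I_{V_i}+\fm_x^{\,l}\qquad\text{for all }x\in Z_i.
\end{equation}
Indeed, if $\tau_j=m^{1/j}$, take a finite linear projection $\varphi(V_i)\to\PP^j$ and pull back a nonzero form with multiplicity at least $l$ at the images of the points of $Z_i$. In the other case, note that up to terms of lower order the forms of degree $q$ restrict to a space of dimension at least $Dq^j/j!$ on $V_i$. By (2), the number of conditions in \eqref{eq:h} is at most $m\binom Njl^j/j!$ up to terms of lower order. This is smaller, because $\binom Nj\leq(3N/j)^j$.

Let $H=\frac1q\operatorname{div}(h)$ and $\theta_i=\max_{x\in Z_i}\lct_x(\Delta_i;H)$. This is a positive rational number, since $H$ contains no lc center through a point of $Z_i$. Put $\Delta'=\Delta_i+\theta_iH$. The set $Z'$ of points of $Z$ at which $(Y,\Delta')$ is lc consists of the points of $Z_i$ where the maximum is attained. At each $x\in Z'$ the minimal center $V'_x$ of $(Y,\Delta')$ lies in $V_i\cap\operatorname{Supp}H$, so it has dimension less than $j$. We also have
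\begin{equation}\label{eq:drop}
\beta_x(\Delta')\leq\beta_x(\Delta_i)-\frac{\theta_i}{\tau_j+\eta}\qquad\text{for }x\in Z'.
\end{equation}
To see this, put $\beta=\beta_x(\Delta')$ and let $p$ be a sufficiently divisible positive integer. The ideal $h^{p\theta_i/q}\fm_x^{p\beta}$ has threshold at least $1/p$ with respect to $\Delta_i$, and by \eqref{eq:h} it is contained in $I_{V_i}+\fm_x^{p(\beta+\theta_il/q)}$. So Lemma \ref{lem:lct} gives $\beta+\theta_il/q\leq\beta_x(\Delta_i)$.

Let $V_{i+1}$ be one of the $V'_x$ of largest dimension, and let $Z_{i+1}=\{x\in Z'\mid V'_x=V_{i+1}\}$. For $z\in Z'\setminus Z_{i+1}$ the center $V'_z$ misses $Z_{i+1}$, as otherwise it would contain $V_{i+1}$ and hence be equal to it. Choose a hypersurface section of $Y$ that contains all these $V'_z$ and misses $Z_{i+1}$. We obtain $\Delta_{i+1}$ by adding to $\Delta'$ a positive multiple of it, of class at most $\eta L$. This changes nothing near $Z_{i+1}$, and the new pair is not lc at any other point of $Z$. By \eqref{eq:drop},
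\[ \theta_i\leq(\rho_i-\rho_{i+1})(\tau_{\dim V_i}+\eta).\]

After at most $N$ steps we reach a divisor $\Delta\sim_\QQ tL$ for which the center is a point $x\in Z$. Since $N=\rho_0\geq\rho_1\geq\dots\geq0$ and $\rho_i\leq\dim V_i$, we have
\[ t\leq\int_0^N\max_{u\leq j\leq N}\tau_j\,du+2N\eta.\]
By \eqref{eq:budget}, we get $t<\alpha$ if $\eta$ was chosen small enough.

For small rational $\varepsilon>0$ put $\gamma=\beta_x((1-\varepsilon)\Delta)$, which tends to $0$ with $\varepsilon$, and let $\cJ=\cJ((1-\varepsilon)\Delta;\fm_x^\gamma)$. The zero scheme of $\cJ$ has $x$ as an isolated point. It also contains $Z\setminus\{x\}$, where $(Y,\Delta)$ is not lc. The sheaf $L\otimes\fm_x$ is globally generated and $(\alpha-(1-\varepsilon)t-\gamma)L$ is nef and big. Hence
\[ H^1\big(Y,\cO_Y(K_Y+\alpha L)\otimes\cJ\big)=0\]
by Nadel vanishing \cite[\S9.4]{Laz}. So there is a section of $K_Y+\alpha L$ that is nonzero at $x$ and vanishes on $Z\setminus\{x\}$.
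\end{proof}

\begin{cor}\label{cor:separate}
Suppose that $N\leq M$. Then \eqref{eq:budget} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $m\leq D$ and $\alpha>3M(1+\log M)$;
\item[(ii)] $m\leq d^{\,c}$, $m\leq D(1+\log M)^{-2c}$ and $\alpha>6M+c\sqrt d\,\log d$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (i) we have $\tau_j\leq3M/j$, and $\sum_{i\leq M}1/i\leq1+\log M$. In case (ii) we have
\[ \tau_j\leq\frac{3M}{j(1+\log M)}\ \text{ if } j\leq2c,\qquad \tau_j\leq\sqrt d\ \text{ if } j\geq2c,\qquad \tau_j\leq3\ \text{ if } j\geq c\log d.\]
So the terms of \eqref{eq:budget} with $i\leq c\log d$ contribute at most $3M+c\sqrt d\log d$, and the others contribute at most $3M$.
\end{proof}

\section{Proofs}

We first bound the covering gonality. Then we pass to arbitrary curves, prove the upper bounds, and choose the parameter $k$.

Until the end of Proposition \ref{prop:covgon} we work in Set-Up \ref{setup}, with $f$ general and $F=F_f$. Let $\cS$ be the tautological subbundle on $\GG$, so that $F$ is the zero scheme of the section of $\cE=\Sym^d\cS^*$ defined by $f$. Let $J\subset\CC[x_0,\dots,x_r]$ be the ideal of the points $[u_i]\in\PP^r$, and let $\cK\subset\cE$ be the saturation of the image of the multiplication map
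\begin{equation}\label{eq:mult}
J_{d-k}\otimes\Sym^k\cS^*\longrightarrow\cE.
\end{equation}
The points $[u_i]$ impose independent conditions on forms of degree $d-k-1$. Hence $J$ is $(d-k)$-regular, and $J_{d-k}$ generates $J_d$. Over $\Aff$ the coordinates $x_i$ trivialize $\cS^*$. There we have $\cK=J_d\otimes\cO$, and the map $\cE\to\cE/\cK\cong\cO^{\oplus R}$ is evaluation at the $u_i$. Write $\det\cK=\cO_\GG(\alpha)$.

\begin{claim}\label{claim:alpha}
We have $\alpha\geq4^{-r}k^2\nu$.
\end{claim}

\begin{proof}
The bundle $\Sym^k\cS^*$ has slope $k/(r+1)$. It is semistable, because it is an irreducible homogeneous bundle and its Harder--Narasimhan filtration is homogeneous. So the image of \eqref{eq:mult}, and hence also $\cK$, has slope at least $k/(r+1)\geq 2^{-r}k$. Since $k\leq d/2$, the rank of $\cK$ is
\[ c-R=\sum_{t=d-k}^d\nu_t\geq k\,2^{-(r-1)}\nu.\qedhere\]
\end{proof}

\begin{prop}\label{prop:covgon}
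The following statements hold.
\begin{enumerate}
\item[(i)] If $4^{-r}k^2\nu>3M(1+\log M)$, then $\covgon(F)>D$.
\item[(ii)] If $4^{-r}k^2\nu>6M+c\sqrt d\log d$, then $\covgon(F)>D(1+\log M)^{-2c}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\GG^\circ\supset\Aff$ be the open set on which the torsion-free sheaf $\cE/\cK$ is locally free. Its complement has codimension at least $2$. The forms of degree $d$ generate $\cE$, and $f$ is general. So the complement of $F^\circ=F\cap\GG^\circ$ has codimension at least $2$ in $F$, and the image of $f$ in $\cE/\cK$ vanishes on a smooth subscheme of $\GG^\circ$ of codimension $R$. This subscheme meets $\Aff$ in $Y_f$. Let $Y^\circ$ be its component containing $F^\circ$.

Let $Y$ be a projective resolution of the closure of $Y^\circ$ in $\GG$ which is an isomorphism over $Y^\circ$, and let $L$ be the pullback of $\cO_\GG(1)$. On $Y^\circ$ the form $f$ defines a section of $\cK$. Its zero scheme is $F^\circ$, which has codimension $c-R=\operatorname{rank}\cK$ in $Y^\circ$. By adjunction,
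\[ K_{F^\circ}=(K_Y+\alpha L)|_{F^\circ}.\]
Since sections extend across subsets of codimension $2$, we get a restriction map
\begin{equation}\label{eq:restrict}
H^0(Y,K_Y+\alpha L)\longrightarrow H^0(F,K_F).
\end{equation}

Let $U\subset F^\circ$ be the open set of Corollary \ref{cor:degree}. If $V\subset Y$ is an irreducible subvariety of dimension $j\geq1$ through a point of $U$, then $L^j\cdot V\geq D$. Indeed, cutting the image of $V$ with $j-1$ general hyperplanes through that point produces a curve in $Y_f$ through it, of degree at most $L^j\cdot V$.

Now put $m=\covgon(F)$. We use the trace argument of \cite{BDELU}. Choose a smooth family $\mathcal C\to T$ of curves of gonality $m$ over a smooth base, with a dominant generically finite morphism $\mathcal C\to F$ that maps a general fiber $C$ birationally onto its image. A general fiber of a map $C\to\PP^1$ of degree $m$ consists of $m$ distinct points. It lies in the \'etale locus of $\mathcal C\to F$ and maps bijectively onto a subset $Z\subset U$.

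Suppose that (i) or (ii) fails. Note that $D\leq P\leq d^{\,c}$. By Claim \ref{claim:alpha}, Corollary \ref{cor:separate} and Proposition \ref{prop:separate}, some section of $K_Y+\alpha L$ is nonzero at exactly one point of $Z$. Restrict it to $F$ by \eqref{eq:restrict} and pull it back to $\mathcal C$. As $K_{\mathcal C}|_C\cong K_C$, we obtain a holomorphic $1$-form on $C$ that is nonzero at exactly one point of an unramified fiber of $C\to\PP^1$. Its trace is a nonzero holomorphic $1$-form on $\PP^1$, which is impossible.
\end{proof}

The next lemma is an instance of the Grassmannian technique of Riedl and Yang \cite{RY2}. In our situation it has a short direct proof.

\begin{lem}\label{lem:all}
Let $X\subset\PP^n$ be a very general hypersurface and $X'\subset\PP^{n+\delta}$ a general hypersurface, both of degree $d$, where $\delta=\dim F_r(X)$. Then
\[ \mingon(F_r(X))\geq\covgon(F_r(X')).\]
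\end{lem}

\begin{proof}
For integers $m$ and $l$, the curves of degree $l$ and gonality at most $m$ form a constructible subset of the Chow variety of $\GG$. Let $\mathcal H_{m,l}$ be its closure. Every component of a limit of curves of gonality at most $m$ again has gonality at most $m$, for instance by the theory of admissible covers \cite{HM}. So this holds for every component of a cycle in $\mathcal H_{m,l}$.

Let $\mathcal I$ be the vector bundle over $\GG$ of pairs $(\Lambda,f)$ with $\Lambda\in F_f$. Let $\Sigma_{m,l}\subset\mathcal I$ be the closed set of pairs for which some cycle in $\mathcal H_{m,l}$ passes through $\Lambda$ and is supported in $F_f$. Take $m=\mingon(F_r(X))$. As $X$ is very general, some $\Sigma_{m,l}$ dominates the space of forms, and so it has codimension at most $\delta$ in $\mathcal I$. It is invariant under $\mathrm{GL}_{n+1}$. Hence its fiber over $\Lambda_0$ has a component $\Sigma$ of codimension at most $\delta$ in the vector space $\mathcal I_0$ of forms vanishing on $\Lambda_0$. This component is a cone, so $0\in\Sigma$.

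Take any point of $F_r(X')$, and choose coordinates $(x,y')$ on $\PP^{n+\delta}$ in which it is the plane $\{y'=0\}$. Let $f'$ be the equation of $X'$, and consider the morphism
\[ \Hom(\CC^s,\CC^{s+\delta})\longrightarrow\mathcal I_0,\qquad B\longmapsto f'(x,By).\]
It sends $0$ to $0$. So the preimage of $\Sigma$ is nonempty, and it has codimension at most $\delta$ because $\mathcal I_0$ is smooth. The maps $B$ that are not injective form a subset of codimension $\delta+1$. Therefore $f'(x,By)\in\Sigma$ for some injective $B$. The embedding $(x,y)\mapsto(x,By)$ then gives a curve of gonality at most $m$ in $F_r(X')$ through the chosen point.
\end{proof}

\begin{lem}\label{lem:upper}
For general $X$ we have $\irr(F)\leq d^{\,c}$. If $s\geq\binom{d+r-1}{r}$, then $\irr(F)\leq d^\nu P$.
\end{lem}

\begin{proof}
The variety $F\cap\Aff$ is defined by the $c$ coefficients of $f(x,\Phi x)$, which have degree at most $d$ in $\Phi$. By B\'ezout's theorem, a general linear projection $F\cap\Aff\to\CC^\delta$ has degree at most $d^{\,c}$.

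For the second bound write $\Phi x=x_0v+\Psi x'$, where $v\in\CC^s$, $\Psi\in\CC^{rs}$ and $x'=(x_1,\dots,x_r)$. There are $\nu_{d-a}$ monomials of degree $d$ in $x$ in which $x_0$ has exponent $a$, and their coefficients in $f(x,\Phi x)$ have degree at most $a$ in $v$. The $\nu$ equations with $a=0$ involve only $\Psi$. As $f$ is general, they define a subscheme $W\subset\CC^{rs}$ of pure dimension $rs-\nu$, whose projective closure has degree at most $d^\nu$.

The number of remaining equations is $c-\nu=\binom{d+r-1}{r}\leq s$. If $f$ is general among the forms vanishing on $\Lambda_0$, then at $\Psi=0$ their linear parts in $v$ are general, hence independent. By translation, it follows that for general $f$ the general fiber of $F\cap\Aff\to W$ has dimension $s-c+\nu$. So the image has dimension $rs-\nu$. Take general linear maps
\[ \pi_1:\CC^{rs}\to\CC^{rs-\nu},\qquad\pi_2:\CC^s\to\CC^{s-c+\nu}.\]
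Then $\Phi\mapsto(\pi_1\Psi,\pi_2v)$ is a generically finite map $F\cap\Aff\to\CC^\delta$. In a general fiber there are at most $d^\nu$ values of $\Psi$, and for each of them at most $P$ values of $v$ by B\'ezout's theorem.
\end{proof}

In the last two proofs, all implied constants depend only on $r$. Note that $\nu\asymp d^{r-1}$, $c\asymp d^r$, $M\asymp n$ and $\nu=O(n)$. Put $Q=\sqrt{nd^{r-1}}$.

The upper bounds in both theorems are given by Lemma \ref{lem:upper}. Since $n+\delta\leq(r+2)n$, Lemma \ref{lem:all} shows that it is enough to prove the lower bounds for $\covgon(F)$, with $X$ general and $n$ arbitrary. We may assume that $n\leq d^{r+1}$, because otherwise $Q\geq d^r$ and the lower bounds are less than $1$ for suitable $\kappa$. In particular $1+\log M=O(\log d)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let
\[ k=\Big\lceil\kappa_1\big(\sqrt{n/\nu}+d^{4/5}\big)\Big\rceil.\]
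Since $c\sqrt d\log d=O(\nu d^{8/5})$, we can choose $\kappa_1\geq1$, depending only on $r$, so that the hypothesis of Proposition \ref{prop:covgon}(ii) holds. We have
\[ (k\nu+2M/k)\log d=O\big(Q\log d+d^{r-1/5}\log d\big)=O(Q\log d+d^r).\]
If $k>d/2$, then $c=O(k\nu)$, and the asserted lower bound is less than $1$ for suitable $\kappa$. If $k\leq d/2$, the proposition gives
\begin{align*}
\log\covgon(F)&\geq\log P-(k\nu+2M/k)\log d-2c\log(1+\log M)\\
&\geq\log P-O(Q\log d+d^r\log\log d).
\end{align*}
It remains to compare $P$ with $d^{\,c}$. Since $c=\sum_{t=0}^d\nu_t$, we have
\[ c\log d-\log P=\nu\log d+\sum_{a=1}^d\nu_{d-a}\log\frac da\leq\nu\Big(\log d+\log\frac{d^d}{d!}\Big)\leq2\nu d=O(d^r).\]
This proves the lower bound. If $n=o(d^{r+1})$, then $Q=o(d^r)$, so both error terms are $o(c\log d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
This time let
\[ k=\Big\lceil\kappa_2\sqrt{(n\log d)/\nu}\,\Big\rceil,\]
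where $\kappa_2\geq1$ depends only on $r$ and is so large that the hypothesis of Proposition \ref{prop:covgon}(i) holds. Then $k\nu+2M/k=O(Q\sqrt{\log d})$. If $k>d/2$, then $\log P\leq c\log d=O(k\nu\log d)$, and the asserted lower bound is again less than $1$ for suitable $\kappa$. Otherwise the proposition gives
\[ \log\covgon(F)\geq\log P-(k\nu+2M/k)\log d\geq\log P-O\big(Q(\log d)^{3/2}\big).\qedhere\]
\end{proof}

\end{document}
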